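\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand\bR{\mathbb{R}}
\newcommand\bM{\mathbb{M}}
\newcommand\Da{\mathsf{D}^{\alpha}}
\newcommand\fM{\mathfrak{M}}
\newcommand\fF{\mathfrak{F}}
\newcommand\fm{\mathfrak{m}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cW{\mathcal{W}}
\newcommand\cG{\mathcal{G}}
\newcommand\cE{\mathcal{E}}
\newcommand\cT{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nonlocal Bellman equations in weighted Sobolev spaces]{Nonlocal Bellman equations with general stable operators in weighted Sobolev spaces}
\author{Claude}
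\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove maximal $L_p$ regularity for fully nonlinear convex equations of order $\alpha\in(0,2)$ built from arbitrary nondegenerate symmetric stable operators. The spectral measures may be singular, and they may depend on $x$ with small mean oscillation. For all sufficiently large $p$, we obtain the counterpart of Caffarelli's $W^2_p$ estimate, together with the unique solvability of the Dirichlet problem on bounded $C^1$ open sets in weighted Sobolev spaces.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the Dirichlet problem for the nonlocal Bellman equation
\begin{equation}\label{bellman}
\begin{cases}
\sup_{\beta\in\mathcal B}\big(L^{\mu_\beta(x)}u(x)+f_\beta(x)\big)=0,\quad &x\in D,\\
u(x)=0, &x\in D^c,
\end{cases}
\end{equation}
where $D\subset\bR^d$, $d\ge2$, is a bounded $C^1$ open set. Here $\alpha\in(0,2)$, and for a finite measure $\mu$ on the unit sphere $S=S^{d-1}$,
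\begin{equation*}
L^\mu u=\int_S L_\omega u\,\mu(d\omega),\qquad
L_\omega u(x)=\frac12\int_0^\infty\frac{u(x+r\omega)+u(x-r\omega)-2u(x)}{r^{1+\alpha}}\,dr .
\end{equation*}
Thus $L^\mu$ generates a symmetric $\alpha$-stable process with spectral measure $\mu$, and \eqref{bellman} describes the optimal control of such processes up to the exit time from $D$. The measures are nondegenerate, but they need not have densities or dominate a common measure. A simple example, with $\Delta^{\alpha/2}:=-(-\Delta)^{\alpha/2}$, is
\begin{equation}\label{example}
\max\Big\{\Delta^{\alpha/2}u,\ -\sum_{i=1}^d(-\partial_i^2)^{\alpha/2}u\Big\}=f .
\end{equation}

For a single operator $L^\mu$ with $\mu$ independent of $x$, Dong and Ryu \cite{DR} solved the Dirichlet problem on $C^{1,\tau}$ open sets in Krylov's weighted Sobolev spaces. They proved that
\begin{equation}\label{intro_est}
\int_D\big(|d_x^{-\alpha/2}u|^p+|d_x^{\alpha/2}\Delta^{\alpha/2}u|^p\big)d_x^{\theta-d}\,dx
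\le N\int_D|d_x^{\alpha/2}f|^pd_x^{\theta-d}\,dx
\end{equation}
for $\theta$ in a suitable range, where $f=L^\mu u$ and $d_x=\dist(x,D^c)$. See \cite{CKR} for the fractional Laplacian.

For second-order equations, the $L_p$ theory extends well beyond linear operators. Caffarelli \cite{Ca} proved $W^2_p$ estimates for convex fully nonlinear equations, and equations with VMO coefficients were solved in \cite{K10,DKL,DK}. To our knowledge, a nonlocal counterpart of Caffarelli's estimate has been available only for the kernels $(ay\cdot y)|y|^{-d-\alpha-2}$, with $a$ a matrix, which were introduced by Guillen and Schwab \cite{GS}. See Yu \cite{Yu} and Kitano \cite{Ki}. In that class the equation depends on $u$ only through the Hessian of a Riesz potential of $u$. Some restriction on the kernels is to be expected: Jiang and Xu \cite{JX} found uniformly elliptic nonhomogeneous kernels for which integral Aleksandrov--Bakelman--Pucci estimates fail.

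We show here that homogeneity of the kernels is enough. For all large $p$ and $d-1<\theta<\alpha p/2$, problem \eqref{bellman} has a unique solution in the spaces of \cite{DR}, and \eqref{intro_est} holds with $f=\sup_\beta|f_\beta|$. The measures $\mu_\beta(x)$ only need to have small mean oscillation in a weak metric, so the directions of the jumps may vary discontinuously with $x$. We also prove estimates in the whole space and in the interior. Apart from perturbative cases and the class in \cite{Ki}, we know of no earlier $H^\alpha_p$ estimate for \eqref{bellman}, even for two operators with smooth spectral densities.

The proof treats the function $\omega\mapsto L_\omega u(x)$ as the Hessian of $u$ at $x$. For large $p$, it is controlled by $\Delta^{\alpha/2}u$ in a space that is compactly embedded in $C(S)$. Bass and Chen \cite{BC} used a related maximal estimate over directions for linear equations with continuous coefficients. In Section \ref{sec_max}, we prove an auxiliary maximum principle with $L_p$ data. It comes from solving a smoothed extremal equation perturbatively in a BMO space with a Coifman--Rochberg weight \cite{CR}, somewhat in the spirit of \cite{U,Sa}. Section \ref{sec_zero} combines it with a barrier to get the weighted zeroth order estimate.

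The main step is in Section \ref{sec_high}. We show that the Hessians of approximate solutions converge \emph{strongly}, and that entire solutions whose Hessians are bounded in the mean have constant Hessians. These two facts give a sharp function estimate. They take the place of the $W^{2,\varepsilon}$ and Evans--Krylov estimates in the second-order theory. The use of sharp functions for Bellman equations goes back to Krylov \cite{K10}. The averaging of solutions and the use of a Liouville theorem for concave nonlocal equations are ideas of \cite{CS11,Se}. The Lebesgue point argument in Lemma \ref{lem_stab} is modeled on the stability theory of $L_p$-viscosity solutions \cite{CCKS}. Finally, the linearized equation has merely measurable coefficients, so the usual method of continuity does not apply. In Section \ref{sec_proof} we give a version of it based on weak convergence.

We mention some further related work. The H\"older and Evans--Krylov estimates in \cite{CS09,SS,CS11,Se} require kernels that are bounded below on sets of positive measure, and we use none of them. Boundary regularity in H\"older spaces was studied in \cite{RS16a} for fully nonlinear equations and in \cite{RS16b,GR} for linear equations with singular kernels. For recent $L_p$ estimates for linear nonlocal equations, see \cite{DR2,DJK,R}.

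We use the following notation. The average of $h$ over $E$ is $(h)_E=\fint_Eh$. Cubes have sides parallel to the axes, and $RQ$ is the concentric dilate of a cube $Q$. The Hardy--Littlewood maximal operator is $\bM$, and $\bM_qh=(\bM|h|^q)^{1/q}$. By $\zeta_\varepsilon$ we denote a standard mollifier supported in $B_\varepsilon$. We fix $\chi_0\in C_c^\infty(B_2)$ with $1_{B_{3/2}}\le\chi_0\le1$, and set $\chi_{x,r}(y)=\chi_0(2(y-x)/r)$. Positive constants $N$ and $c$ may change from line to line.

\section{Main results}

Fix $\lambda,\Lambda>0$. Let $\fM$ be the set of nonnegative measures $\mu$ on $S$ such that
\begin{equation*}
\inf_{e\in S}\int_S|e\cdot\omega|^\alpha\,\mu(d\omega)\ge\lambda,\qquad \mu(S)\le\Lambda .
\end{equation*}
This set is convex and weakly compact. After enlarging it, we may assume that it contains the multiple $\mu_0$ of the surface measure for which $L^{\mu_0}=\Delta^{\alpha/2}$.

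For $A\in C(S)$, put $|A|=\max_S|A|$, $\langle\mu,A\rangle=\int_SA\,d\mu$, and
\begin{equation*}
P(A)=\max_{\mu\in\fM}\langle\mu,A\rangle .
\end{equation*}
We write $\Da u(x)$ for the function $\omega\mapsto L_\omega u(x)$, and $P[u]=P(\Da u)$.

\begin{definition}
The class $\fF$ consists of the convex functions $F:C(S)\to\bR$ such that $F(0)=0$ and $F(A+B)-F(A)\le P(B)$ for all $A,B\in C(S)$.
\end{definition}

Functions in $\fF$ are $\Lambda$-Lipschitz. The class is closed under pointwise limits, under averages, and under the maps $F\mapsto t^{-1}F(t\,\cdot)$, $t>0$, and $F\mapsto F(A+\cdot)-F(A)$. By the Hahn--Banach theorem, every linear functional dominated by $P$ belongs to $\fM$. Hence, for each $F\in\fF$ and $A\in C(S)$, there is $\mu\in\fM$ with
\begin{equation}\label{subgrad}
\langle\mu,B\rangle\le F(A+B)-F(A)\quad\text{for all }B\in C(S).
\end{equation}
We use the weak distance
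\begin{equation*}
\dist(F,F')=\sup_{0\ne A\in C^1(S)}\frac{|F(A)-F'(A)|}{\|A\|_{C^1(S)}}\le2\Lambda .
\end{equation*}

\begin{assumption}[$\delta_0,R_0$]\label{assum}
The function $F(A,x)$ is measurable in $x\in\bR^d$, and $F(\cdot,x)\in\fF$ for each $x$. For every ball $B$ of radius at most $R_0\in(0,\infty]$,
\begin{equation*}
\fint_B\fint_B\dist\big(F(\cdot,x),F(\cdot,y)\big)\,dx\,dy\le\delta_0 .
\end{equation*}
\end{assumption}

Let $H^\alpha_p$ be the Bessel potential space on $\bR^d$. To control tails, we use
\begin{equation*}
T(u)=\sup_{x\in\bR^d}(1+|x|)^{-\alpha/2}|u(x)| .
\end{equation*}
For an open set $U$, let $\cW_p(U)$ be the space of $u\in C(\bR^d)$ such that $T(u)<\infty$ and $\Delta^{\alpha/2}u\in L_{p,\mathrm{loc}}(U)$ in the sense of distributions. Lemmas \ref{lem_lin} and \ref{lem_loc} show that, for $p\ge6d/\alpha$, such a function is locally in $H^\alpha_p$ on $U$, and $\Da u\in L_{p,\mathrm{loc}}(U;C(S))$. Equations and inequalities are therefore understood almost everywhere.

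Our first result concerns the whole space and the interior.

\begin{theorem}\label{thm_whole}
There is $p_0=p_0(d,\alpha,\lambda,\Lambda)\ge6d/\alpha$ with the following property. For each $p\in(p_0,\infty)$ there are $\delta_0,N>0$, depending only on $d,\alpha,\lambda,\Lambda,p$, such that under Assumption \ref{assum}:

$(i)$ for $u\in H^\alpha_p$,
\begin{equation*}
\|\Da u\|_{L_p(\bR^d)}\le N\|F(\Da u,\cdot)\|_{L_p(\bR^d)}+NR_0^{-\alpha}\|u\|_{L_p(\bR^d)};
\end{equation*}

$(ii)$ for $u\in\cW_p(B_3)$,
\begin{equation*}
\|\Da u\|_{L_p(B_1)}\le N\|F(\Da u,\cdot)\|_{L_p(B_2)}+N(1+R_0^{-\alpha})T(u).
\end{equation*}
\end{theorem}

Next we recall the weighted spaces of \cite{K99,Lo}. Let $D$ be a bounded $C^1$ open set. Take nonnegative $\xi_n\in C_c^\infty(D)$, $n\in\mathbb Z$, supported where $d_x$ is comparable to $e^n$, with $|D^m\xi_n|\le N_me^{-mn}$ and $\sum_n\xi_n\ge c$ in $D$. Then
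\begin{equation*}
\|u\|_{H^\alpha_{p,\theta}(D)}^p=\sum_ne^{n\theta}\|(\xi_nu)(e^n\cdot)\|_{H^\alpha_p}^p,\qquad
\|f\|^p_{L_{p,\theta}(D)}=\int_D|f|^pd_x^{\theta-d}\,dx .
\end{equation*}
Let $\psi\in C^1(\overline D)\cap C^\infty(D)$ be a regularized distance, as in \cite[Section 2]{KK}. It is comparable to $d_x$, $\nabla\psi\neq0$ on $\partial D$, and for $m\geq2$ the function $d_x^{m-1}|D^m\psi|$ tends to zero as $d_x\to0$. We set
\begin{equation*}
\|u\|_{\cH}=\|\psi^{-\alpha/2}u\|_{H^\alpha_{p,\theta}(D)},\qquad
\|f\|_{\cL}=\|\psi^{\alpha/2}f\|_{L_{p,\theta}(D)},
\end{equation*}
and denote the corresponding spaces by $\cH$ and $\cL$. Elements of $\cH$, and $\psi$ itself, are extended by zero outside $D$.

The main theorem of the paper is the following.

\begin{theorem}\label{thm_dom}
Let $p>p_0$, and let $F$ satisfy Assumption \ref{assum} with $\delta_0$ from Theorem \ref{thm_whole}. Let $D$ be a bounded $C^1$ open set, $d-1<\theta<\alpha p/2$, and $\bar f\in\cL$. Suppose that $G(A,x)$ is measurable in $x\in D$, and that
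\begin{equation*}
G(\cdot,x)-G(0,x)\in\fF,\qquad |G(A,x)-F(A,x)|\le\bar f(x)
\end{equation*}
for all $x\in D$ and $A\in C(S)$. Then there is a unique $u\in\cH$ such that $G(\Da u(x),x)=0$ a.e. in $D$. Moreover,
\begin{equation*}
\|u\|_{\cH}+\|\Da u\|_{\cL}\le N\|\bar f\|_{\cL},
\end{equation*}
where $N=N(d,\alpha,\lambda,\Lambda,p,\theta,R_0,D)$.
\end{theorem}

\begin{remark}
The choice $G=F-f$ gives the equation $F(\Da u,x)=f$. In particular, \eqref{example} is covered, with $R_0=\infty$. For \eqref{bellman} with countable $\mathcal B$ and $\mu_\beta(x)\in\fM$, take
\begin{equation*}
F=\sup_\beta\langle\mu_\beta(x),A\rangle,\qquad G=\sup_\beta\big(\langle\mu_\beta(x),A\rangle+f_\beta(x)\big),\qquad \bar f=\sup_\beta|f_\beta| .
\end{equation*}
A linear example is $\sum_i|\sigma_i(x)|^\alpha L_{\sigma_i(x)/|\sigma_i(x)|}$, where the $\sigma_i$ are the columns of a VMO matrix $\sigma$ with $\sigma$ and $\sigma^{-1}$ bounded. Up to a constant, this is the generator of $dX_t=\sigma(X_{t-})\,dZ_t$ for a cylindrical stable process $Z$. Concave equations are handled by changing the sign of $u$.
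\end{remark}

\begin{remark}
The range of $\theta$ contains $\theta=d$. Its lower end cannot be improved, because $(1-|x|^2)_+^{\alpha/2}\notin\cH$ when $D=B_1$ and $\theta\le d-1$. A lower bound on $p$ is also necessary. Indeed, if $\mu_0+\delta_\omega\in\fM$ for all $\omega$, then $P[\chi_0]\ge c|x|^{-1-\alpha}$ for large $x$, so $P[\chi_0]\notin L_p$ for $p\le d/(1+\alpha)$. We do not determine the best $p_0$ or the best upper bound for $\theta$, and we do not treat parabolic equations.
\end{remark}

\section{Analysis of directional operators and distance functions}

Put $\kappa=\alpha/6$ and $q_1=d/\kappa$. Let $X=W^{\kappa}_{q_1}(S)$, with the norm
\begin{equation*}
|A|_X^{q_1}=\int_S|A(\omega)|^{q_1}d\omega+\int_S\int_S\frac{|A(\omega)-A(\omega')|^{q_1}}{|\omega-\omega'|^{2d-1}}\,d\omega\,d\omega' .
\end{equation*}
Since $\kappa q_1>d-1$, the space $X$ is compactly and densely embedded in $C(S)$. It is isometric to a closed subspace of an $L_{q_1}$ space with $q_1>2$. Hence it is reflexive, and by \cite{BCL},
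\begin{equation}\label{smooth}
|A+B|_X^2+|A-B|_X^2-2|A|_X^2\le2q_1|B|_X^2 .
\end{equation}

Below, \emph{periodic} means $4$-periodic in each coordinate, and $Q_0=[-2,2]^d$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem_lin}
Let $q_1\le p<\infty$ and $\mu\in\fM$. The following estimates hold with $N=N(d,\alpha,\lambda,\Lambda,p)$.

$(i)$ For $u\in H^\alpha_p$, we have $\|\Da u\|_{L_p(\bR^d;X)}\le N\|L^\mu u\|_{L_p}$.

$(ii)$ Let $\varepsilon\ge0$. Let $u$ be periodic and locally in $W^2_p$, or only in $H^\alpha_p$ if $\varepsilon=0$. Put $H=\Da u$ and $h=\varepsilon\Delta u+L^\mu u$. Then, for each cube $Q$ and $a\in\bR$,
\begin{equation*}
\Big(\fint_Q|H-(H)_Q|_X^p\Big)^{1/p}\le N\sup_{R\ge1}R^{-\kappa}\Big(\fint_{RQ}|h-a|^p\Big)^{1/p}.
\end{equation*}
\end{lemma}

\begin{lemma}\label{lem_loc}
Let $p\ge q_1$, $1\le\rho<\rho+h\le4$, and $0<t\le h/2$. Suppose that $T(u)<\infty$ and
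\begin{equation*}
Z:=t^{\alpha/3}\|\Delta^{\alpha/2}u\|_{L_p(B_{\rho+h})}+t^{-\alpha/2}T(u)<\infty .
\end{equation*}
Then $[u]_{C^{\alpha/2}(B_{\rho+h/2})}\le NZ$. Moreover, for $\chi\in C_c^\infty(B_\rho)$ we have $\chi u\in H^\alpha_p$, and
\begin{equation}\label{comm}
\|\Da(\chi u)-\chi\Da u\|_{L_p(\bR^d)}\le Nh^{-\alpha}\|\chi\|_{C^2}Z .
\end{equation}
\end{lemma}

\begin{proof}
We start from the classical estimate
\begin{equation*}
[v]_{C^{\alpha/2}(B_{1/2})}\le N\|\Delta^{\alpha/2}v\|_{L_p(B_1)}+NT(v).
\end{equation*}
To see it, subtract the Riesz potential of $1_{B_1}\Delta^{\alpha/2}v$ and apply the Poisson formula to the remainder. We use it for $v=u(x+t\,\cdot)$, $x\in B_{\rho+h/2}$, noting that $\alpha/2-d/p\ge\alpha/3$. Pairs of points at distance at least $t/2$ are controlled by $T(u)$. This gives the H\"older bound.

In the sense of distributions,
\begin{equation*}
L_\omega(\chi u)-\chi L_\omega u=\frac12\int_0^\infty\sum_\pm\big(\chi(x\pm r\omega)-\chi(x)\big)u(x\pm r\omega)\,\frac{dr}{r^{1+\alpha}} .
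\end{equation*}
For $r\le h/4$, the sum vanishes unless $x\in B_{\rho+h/4}$, and it is bounded by $N\|\chi\|_{C^2}Zr^{1+\alpha/2}$. The integral over $r>h/4$ is at most
$Nh^{-\alpha}\|\chi\|_{L_\infty}T(u)(1+|x|)^{-1-\alpha}$.
These bounds are uniform in $\omega$. Integration against $\mu_0$ shows that $\Delta^{\alpha/2}(\chi u)\in L_p$. Hence $\chi u\in H^\alpha_p$, the function $\chi\Da u$ is well defined by Lemma \ref{lem_lin}, and \eqref{comm} follows.
\end{proof}

In particular, for $u\in\cW_p(B_4)$,
\begin{equation}\label{loc_norm}
\begin{aligned}
\|\chi_0u\|_{H^\alpha_p}&\le N\|\Delta^{\alpha/2}u\|_{L_p(B_3)}+NT(u),\\
\|\Da u\|_{L_p(B_1)}&\le N\|\chi_0u\|_{H^\alpha_p}+NT(u).
\end{aligned}
\end{equation}
We will often use that $|\Da\chi_{x,r}|\le Nr^{-\alpha}$. We will also use the function $W(x)=2(1+|x|^2)^{\alpha/4}$, which satisfies
\begin{equation}\label{W}
W\ge(1+|x|)^{\alpha/2},\qquad |\Da W|\le N(1+|x|)^{-\alpha/2}.
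\end{equation}

The next lemma is a global version of \cite[Lemma 3.11]{DR} for $C^1$ sets.

\begin{lemma}\label{lem_dist}
Let $D$ be a bounded $C^1$ open set and $0<\gamma<\alpha/2$. There is $b_\gamma\in C(\bR^d)\cap C^\infty(D)$, vanishing outside $D$, such that in $D$
\begin{equation*}
cd_x^\gamma\le b_\gamma\le Nd_x^\gamma,\qquad|\nabla b_\gamma|\le Nd_x^{\gamma-1},\qquad P[b_\gamma]\le-cd_x^{\gamma-\alpha}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $D\ni x_n\to x_*\in\partial D$ and $t_n=\psi(x_n)$. The functions $t_n^{-1}\psi(x_n+t_ny)$ are bounded by $1+N|y|$. They converge to $(1+\nabla\psi(x_*)\cdot y)_+$ locally uniformly, and in $C^2$ near $0$. By the one-dimensional computation in \cite[Corollary 3.7]{DR},
\begin{equation*}
t_n^{\alpha-\gamma}L_\omega\psi^\gamma(x_n)\to-c_\gamma|\nabla\psi(x_*)\cdot\omega|^\alpha
\end{equation*}
uniformly in $\omega$, with $c_\gamma>0$. Thus, for some $\varepsilon>0$, we have $P[\psi^\gamma]\le-cd_x^{\gamma-\alpha}$ wherever $0<\psi^\gamma\le\varepsilon$.

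Take a smooth concave function $\Phi$ that equals $t$ for $t\le\varepsilon/2$ and is constant for $t\ge\varepsilon$. Put $b_\gamma=\Phi(\psi^\gamma)$. With $t=\psi^\gamma(x)$, concavity gives
\begin{equation*}
b_\gamma(y)-b_\gamma(x)\le\Phi'(t)(\psi^\gamma(y)-t)-(\Phi(t)-t\Phi'(t))1_{D^c}(y).
\end{equation*}
Every jump longer than the diameter of $D$ leaves $D$. Therefore
\begin{equation*}
P[b_\gamma](x)\le\Phi'(t)P[\psi^\gamma](x)-c(\Phi(t)-t\Phi'(t)).
\end{equation*}
This is the claim when $t\le\varepsilon/2$. For $t>\varepsilon/2$, the first term is at most $-ct\Phi'(t)$, so the sum is at most $-c\Phi(\varepsilon/2)$.
\end{proof}

\section{A priori estimates for solutions}

\subsection{A maximum principle}\label{sec_max}

The following lemma determines $p_0$.

\begin{lemma}\label{lem_per}
There are $p_0\ge q_1$ and $N$, depending only on $d,\alpha,\lambda,\Lambda$, such that for every continuous periodic $f\ge0$ there is a smooth periodic $\phi$ with
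\begin{equation*}
|\phi|\le N\|f\|_{L_{p_0}(Q_0)},\qquad P[\phi]\le-f+N\|f\|_{L_{p_0}(Q_0)} .
\end{equation*}
\end{lemma}

\begin{proof}
Assume that $f\not\equiv0$. In Steps 1--3 the constants do not depend on $p_0$.

\textbf{1.} We smooth $P$. Let $\Lambda_1$ be its Lipschitz constant on $X$, and $K=1+\Lambda_1^2/4$. For $A\in X$ and $s>0$, define
\begin{equation*}
\Gamma(A,s)=\inf_{B\in X}\big(P(B)+s^{-1}|A-B|_X^2\big)+Ks .
\end{equation*}
This function is jointly convex, and
\begin{equation}\label{Gam1}
P(A)+s\le\Gamma(A,s)\le P(A)+Ks .
\end{equation}
It follows that $\Gamma$ is $K$-Lipschitz in $s$. Also $\Gamma(A+B,s)-\Gamma(A,s)\le P(B)$, so every subgradient $\mu$ of $\Gamma(\cdot,s)$ at $A$ lies in $\fM$. By \eqref{smooth}, the second difference of $\Gamma(\cdot,s)$ with increment $B$ is at most $2q_1|B|_X^2/s$. Hence
\begin{equation}\label{Gam2}
0\le\Gamma(A+B,s)-\Gamma(A,s)-\langle\mu,B\rangle\le2q_1|B|_X^2/s .
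\end{equation}

\textbf{2.} Let $w=\bM_{p_0/2}f$. It is periodic, bounded, and bounded away from zero, and $w\ge f$. By \cite{CR}, $\|\log w\|_{\mathrm{BMO}}\le\delta:=N(d)/p_0$. Write $\bar w_Q=\exp(\log w)_Q\le(w)_Q$.

Note that $|(\log w)_{RQ}-(\log w)_Q|\le N\delta\log(2R)$ and $|e^t-1|\le|t|e^{|t|}$. For small $\delta$, the John--Nirenberg inequality therefore gives, for all $Q$ and $R\ge1$,
\begin{equation}\label{weight}
\begin{gathered}
\Big(\fint_Qw^{2q_1}\Big)^{1/(2q_1)}\le N\bar w_Q,\qquad\bar w_{RQ}\le NR^{\kappa/4}\bar w_Q,\\
\Big(\fint_{RQ}|w-\bar w_Q|^{q_1}\Big)^{1/q_1}\le N\delta R^\kappa\bar w_Q .
\end{gathered}
\end{equation}

For an $X$-valued function $H$, set $[H]=\sup_Q\bar w_Q^{-1}\fint_Q|H-(H)_Q|_X$. The dyadic sharp function of $|H-(H)_Q|_X$ in $Q$ is at most $N[H]\bM(w1_Q)$. By the Fefferman--Stein inequality on a cube,
\begin{equation}\label{JN}
\|H-(H)_Q\|_{L_r(Q;X)}\le N(d,r)[H]\,\|w\|_{L_r(Q)},\qquad1<r<\infty .
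\end{equation}
We take $r=2q_1$, use \eqref{weight}, and sum the differences of the averages over the cubes $2^kQ$. This yields
\begin{equation}\label{JN2}
\Big(\fint_{RQ}|H-(H)_Q|_X^{2q_1}\Big)^{1/(2q_1)}\le N[H]R^{\kappa/4}\bar w_Q .
\end{equation}

\textbf{3.} Let $\phi$ be periodic and locally in $W^2_{q_1}$, with $H=\Da\phi$ and $[H]<\infty$. Suppose that, for some $\varepsilon>0$ and some constant $a$,
\begin{equation}\label{aux}
\varepsilon\Delta\phi+\Gamma(H,w)=a .
\end{equation}
Given $Q$, take $\mu$ from \eqref{Gam2} with $A=(H)_Q$ and $s=\bar w_Q$. Then, for another constant $a'$,
\begin{equation*}
|\varepsilon\Delta\phi+L^\mu\phi-a'|\le K|w-\bar w_Q|+2q_1|H-(H)_Q|_X^2/\bar w_Q .
\end{equation*}
Lemma \ref{lem_lin} $(ii)$ with $p=q_1$, \eqref{weight}, and \eqref{JN2} give
\begin{equation*}
[H]\le N_1(\delta+[H]^2),\qquad N_1=N_1(d,\alpha,\lambda,\Lambda).
\end{equation*}
Put $\eta=1/(4N_1)$. We fix $p_0\ge q_1$ so large that \eqref{weight} holds and $\delta\le\eta/(4N_1)$. Then no solution of \eqref{aux} has $[H]=\eta$.

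\textbf{4.} Fix $\varepsilon>0$, $\beta\in(\alpha,2)$, and $r>\max\{p_0,d/(\beta-\alpha)\}$. Let $E$ be the space of periodic $H^\beta_r$ functions with mean zero. The operator $\Delta^{\alpha/2}$ maps $E$ continuously into $L_\infty$. By Lemma \ref{lem_lin} $(ii)$, the map $\Da:E\to L_r(Q_0;X)$ and the seminorm $[\Da\phi]$ are thus continuous on $E$. Here we used that $(\Da\phi)_{Q_0}=0$.

For $\phi\in E$, let $\Theta\phi\in E$ be the solution of
\begin{equation*}
\varepsilon\Delta\Theta\phi=(\Gamma(\Da\phi,w))_{Q_0}-\Gamma(\Da\phi,w).
\end{equation*}
The map $\Theta$ is continuous. By \eqref{JN}, it sends the closed convex set $\{[\Da\phi]\le\eta\}$ into a bounded subset of $W^2_r(Q_0)$, which is relatively compact in $E$. Schauder's theorem gives $\phi$ in this convex set with
\begin{equation*}
\phi=t\,\Theta\phi,\qquad t=\eta/\max\{\eta,[\Da\Theta\phi]\}.
\end{equation*}
Then \eqref{aux} holds with $\varepsilon/t$ in place of $\varepsilon$. If $t<1$, then $[\Da\phi]=\eta$, which Step 3 excludes. So $t=1$.

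By \eqref{JN} and the maximal theorem,
\begin{equation*}
\|\Da\phi\|_{L_{p_0}(Q_0;X)}\le N\|w\|_{L_{p_0}(Q_0)}\le N\|f\|_{L_{p_0}(Q_0)}.
\end{equation*}
Hence $|\phi|+|a|\le N\|f\|_{L_{p_0}(Q_0)}$, uniformly in $\varepsilon$. By \eqref{Gam1}, $\varepsilon\Delta\phi+P[\phi]+f\le a$. Since $P$ is convex,
\begin{equation*}
P[\phi*\zeta_\rho]\le-f*\zeta_\rho+a+N\varepsilon\rho^{-2}\sup|\phi| .
\end{equation*}
Choosing first $\rho$ and then $\varepsilon$ small, we see that $\phi*\zeta_\rho$ has the required properties.
\end{proof}

\begin{lemma}\label{lem_max}
Let $p\ge p_0$, and let $B$ be a ball of radius $r$. Suppose that $u\in\cW_p(B)$, that $u\le0$ outside $B$, and that $P[u]\ge-f$ on $\{u>0\}$. Then
\begin{equation*}
\sup u\le Nr^{\alpha-d/p}\|f\|_{L_p(\{u>0\})},\qquad N=N(d,\alpha,\lambda,\Lambda).
\end{equation*}
\end{lemma}

\begin{proof}
We may take $B=B_1$ and $p=p_0$. For $t>0$, the set $K=\{u\ge t\}$ is a compact subset of $\{u>0\}$. Put $u^\varepsilon=u*\zeta_\varepsilon$. For small $\varepsilon$, the set $\{u^\varepsilon\ge2t\}$ is a compact subset of $\{u>t\}$. Choose a continuous function $g$ with $0\le g\le(P[u^\varepsilon])_-1_K$, with equality on $\{u^\varepsilon\ge2t\}$.

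Let $\phi$ be given by Lemma \ref{lem_per} for the periodic extension of $g$. Note that $P[\chi_0]\le-c$ in $B_1$. Thus, for a large $N'$, the function
\begin{equation*}
\Phi=\phi+N'\|g\|_{L_p}(1+\chi_0)+t\chi_0
\end{equation*}
is nonnegative and satisfies $P[\Phi]<-g$ in $B_1$.

Suppose that $\sup(u^\varepsilon-\Phi)>2t$. The supremum is then attained at a point where $u^\varepsilon>2t$. At this point $-g\le P[u^\varepsilon]\le P[\Phi]<-g$, which is impossible. So $\sup u^\varepsilon\le3t+N\|(P[u^\varepsilon])_-\|_{L_p(K)}$. It remains to let $\varepsilon\to0$ and then $t\to0$.
\end{proof}

\begin{lemma}\label{lem_stab}
Let $p\ge p_0$, $U$ be open, and $\phi_n\in\cW_p(U)$ with $T(\phi_n)\to0$. Let $h\in L_{p,\mathrm{loc}}(U)$ and $e_n\ge0$. Suppose that $P[\pm\phi_n]\ge\pm h-e_n$ in $U$ for both signs. Then, for every positive $\varpi\in C(U)$,
\begin{equation*}
\int_U|h|^p\varpi\,dx\le N\liminf_{n\to\infty}\int_Ue_n^p\varpi\,dx,\qquad N=N(d,\alpha,\lambda,\Lambda,p).
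\end{equation*}
\end{lemma}

\begin{proof}
We may assume that the lower limit is a finite limit, and that $e_n^p\,dx$ converges vaguely in $U$ to a measure $\fm$. Let $x_0$ be an $L_p$-Lebesgue point of $h$ at which the density of $\fm$ exists. By symmetry, assume that $h(x_0)>0$. For small $r$, put
\begin{equation*}
v=\phi_n-T(\phi_n)W+c\,h(x_0)r^\alpha\chi_{x_0,r}.
\end{equation*}
Then $v\le0$ outside $B_r(x_0)$. If $c$ is small, then $P[v]\ge h-h(x_0)-e_n-NT(\phi_n)$ in $B_r(x_0)$, by \eqref{W}. We apply Lemma \ref{lem_max} and let $n\to\infty$ to get
\begin{equation*}
h(x_0)^p\le N\fint_{B_r(x_0)}|h-h(x_0)|^p+Nr^{-d}\,\fm(\overline B_r(x_0)).
\end{equation*}
Letting $r\to0$, we obtain $|h|^p\le N\,d\fm/dx$ a.e., and the claim follows.
\end{proof}

\subsection{Zeroth order estimates}\label{sec_zero}

In this subsection, $D$ is a bounded $C^1$ open set, $p\ge p_0$, and $d-1<\theta<\alpha p/2$. Put $\gamma=\alpha/2-\theta/p$. The condition on $\theta$ allows us to fix $\gamma_1,\gamma_2$ with
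\begin{equation}\label{gammas}
0<\gamma_1<\gamma,\qquad\gamma+(d-1)/p<\gamma_2<\alpha/2 .
\end{equation}

Choose $x_k\in D$ and $r_k=d_{x_k}/8$ so that the balls $B_{r_k}(x_k)$ cover $D$ and the balls $B_{4r_k}(x_k)$ have bounded overlap. For a solution $u$ and a right-hand side $f$, write
\begin{equation*}
u_k=u(x_k+r_k\,\cdot),\qquad f_k=r_k^\alpha f(x_k+r_k\,\cdot),\qquad \cT(u)^p=\sum_kr_k^{-\gamma p}T(u_k)^p .
\end{equation*}
The localization property of $H^\alpha_p$ \cite[Section 2.4.7]{Tr} gives the equivalences
\begin{equation}\label{whitney}
\|u\|_\cH^p\sim\sum_kr_k^{-\gamma p}\|\chi_0u_k\|_{H^\alpha_p}^p,\qquad
\|f\|_\cL^p\sim\sum_kr_k^{-\gamma p}\|f_k\|^p_{L_p(B_j)},\quad j=1,2,3 .
\end{equation}
In particular, $\cH$ is reflexive and $|u|\le N\|u\|_\cH\,d_x^\gamma$. Hence $\cH\subset\cW_p(D)$, and weakly convergent sequences in $\cH$ converge uniformly on $\bR^d$.

Let $R_{kl}=r_k+r_l+|x_k-x_l|$ and $K_{kl}=(r_k/R_{kl})^{\gamma_2}(R_{kl}/r_l)^{\gamma_1}$. For fixed $l$ and dyadic $r\le R$, there are at most $N(R/r)^{d-1}$ indices $k$ with $r_k\sim r$ and $R_{kl}\sim R$. We sum first over $r\le R$ and then over $R\ge cr_l$. By \eqref{gammas}, we get $\sum_kr_k^{-\gamma p}K_{kl}^p\le Nr_l^{-\gamma p}$. Consequently,
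\begin{equation}\label{schur}
T(u_k)\le\sup_lK_{kl}a_l\ \text{ for all }k\quad\Longrightarrow\quad\cT(u)^p\le N\sum_lr_l^{-\gamma p}a_l^p .
\end{equation}

\begin{lemma}\label{lem_norm}
If $u\in\cH$, then $\|\Da u\|_\cL+\cT(u)\le N\|u\|_\cH$. If $u\in\cW_p(D)$ vanishes outside $D$, then $\|u\|_\cH\le N\|\Delta^{\alpha/2}u\|_\cL+N\cT(u)$.
\end{lemma}

\begin{proof}
For $z\in B_{r_l}(x_l)$ we have $r_k+|z-x_k|\ge cR_{kl}$. Thus
\begin{equation*}
T(u_k)\le N\sup_l\,(r_k/R_{kl})^{\alpha/2}\sup_{B_1}|u_l|\le N\sup_lK_{kl}\|\chi_0u_l\|_{H^\alpha_p}.
\end{equation*}
By \eqref{schur}, $\cT(u)\le N\|u\|_\cH$. The other bounds follow from \eqref{loc_norm} and \eqref{whitney}.
\end{proof}

\begin{lemma}\label{lem_zero}
If $u\in\cH$, $f\in\cL$, and $P[\pm u]\ge-|f|$ in $D$, then $\cT(u)\le N\|f\|_\cL$.
\end{lemma}

\begin{proof}
Fix $k$, and put $a=\gamma_2-\gamma_1$, $\varrho(x)=(r_k^2+|x-x_k|^2)^{1/2}$, and $b=b_{\gamma_1}$. Note that $d_x\le N\varrho(x)$. For $x\in D$,
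\begin{equation*}
L_\omega(b\varrho^a)-\varrho^aL_\omega b=\frac12\int_0^\infty\sum_\pm b(x\pm r\omega)\big(\varrho^a(x\pm r\omega)-\varrho^a(x)\big)\frac{dr}{r^{1+\alpha}} .
\end{equation*}
The sum is bounded by $Nr^2d_x^{\gamma_2-2}$ for $r\le d_x/2$, and by $Nr^{\gamma_2}$ for $r>d_x/2$. The integral is therefore at most $Nd_x^{\gamma_2-\alpha}$ in absolute value. By Lemma \ref{lem_dist}, for a large $N'$ independent of $k$, the function $\Psi=b\varrho^a+N'b_{\gamma_2}$ satisfies
\begin{equation*}
\Psi\sim d_x^{\gamma_1}\varrho^a,\qquad P[\Psi]\le-cd_x^{-\alpha}\Psi\quad\text{in }D.
\end{equation*}

Suppose that $m:=\sup_Du/\Psi>0$. Since $|u|\le Nd_x^\gamma$ and $\gamma>\gamma_1$, this supremum is attained in some ball $B_{r_l}(x_l)$. Put
\begin{equation*}
v=u-m\Psi+c'm\Psi(x_l)\chi_{x_l,2r_l}.
\end{equation*}
Then $v\le0$ outside $B_{2r_l}(x_l)$. If $c'$ is small, then $P[v]\ge-|f|$ in this ball. Lemma \ref{lem_max} gives $m\Psi(x_l)\le N\|f_l\|_{L_p(B_2)}$.

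The same argument applies to $-u$. Since $\Psi\le N\varrho^{\gamma_2}$, we obtain
\begin{equation*}
|u|\le N\varrho^{\gamma_2}\sup_lr_l^{-\gamma_1}R_{kl}^{-a}\|f_l\|_{L_p(B_2)}\quad\text{in }\bR^d .
\end{equation*}
Hence $T(u_k)\le N\sup_lK_{kl}\|f_l\|_{L_p(B_2)}$, and \eqref{schur} completes the proof.
\end{proof}

\subsection{Higher order estimates}\label{sec_high}

Fix $q>p_0$, so that $d/q<\kappa$. For a real-valued or $X$-valued function $h$, set
\begin{equation*}
\|h\|_*=\sup_{R\ge1}|B_R|^{-1/q}\|h\|_{L_q(B_R)}.
\end{equation*}
Then $\|h(\cdot-y)\|_*\le(1+|y|)^{d/q}\|h\|_*$. Thus convolution with a measure having a finite moment of order $\kappa$ is bounded in this norm. Likewise, for $\zeta\in C_c^\infty$, the integral $\int|hL_\omega\zeta|$ is at most $N_\zeta\|h\|_*$, and its part over $B_R^c$ is at most $N_\zeta R^{\kappa-\alpha}\|h\|_*$.

A limit of Hessians, such as a constant, need not be the Hessian of a function. We therefore work with the following class.

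\begin{definition}
A function $H:\bR^d\to X$ is \emph{admissible} if $\|H\|_*<\infty$ and its components $H_\omega(x)=H(x)(\omega)$ satisfy
\begin{equation}\label{compat}
\int H_\omega L_{\omega'}\zeta\,dx=\int H_{\omega'}L_\omega\zeta\,dx\qquad\text{for all }\omega,\omega'\in S,\ \zeta\in C_c^\infty .
\end{equation}
\end{definition}

If $u\in H^\alpha_p$ with $p\ge q$, then $\Da u$ is admissible. Admissibility is preserved by translations and dilations. It is also preserved by weak limits in $L_{q,\mathrm{loc}}(\bR^d;X)$ of sequences that are bounded in $\|\cdot\|_*$.

For $\mu\in\fM$, let $\pi^\mu$ be the probability measure that represents $(1-L^\mu)^{-1}$. It has finite moments of all orders less than $\alpha$. The measure $\pi_0:=\pi^{\mu_0}$ has a density bounded by $N\min\{|x|^{\alpha-d},|x|^{-d-\alpha}\}$. H\"older's inequality on unit balls gives
\begin{equation}\label{pi0}
|\pi_0*h(x)|\le N(1+|x|)^{d/q}\|h\|_* .
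\end{equation}

\begin{lemma}\label{lem_pot}
Let $H$ be admissible, $\mu\in\fM$, and $V=\pi^\mu*\langle\mu,H\rangle$. Then $V\in\cW_q(\bR^d)$, and
\begin{equation*}
\Da V=\pi^\mu*H-H,\qquad\|V\|_*\le N\|H\|_*,\qquad|V(x)|\le N(1+|x|)^{d/q}\|H\|_* .
\end{equation*}
\end{lemma}

\begin{proof}
By Fubini's theorem, \eqref{compat} extends to the test function $\pi^\mu*\zeta$. Integrating it in $\omega'$ against $\mu$, we get
\begin{equation*}
\int VL_\omega\zeta=\int H_\omega L^\mu(\pi^\mu*\zeta)=\int(\pi^\mu*H_\omega-H_\omega)\zeta .
\end{equation*}
In particular, $g=V-\Delta^{\alpha/2}V$ satisfies $\|g\|_*\le N\|H\|_*$. Testing with $\pi_0*\zeta$ shows that $V=\pi_0*g$. Now use \eqref{pi0} and Lemma \ref{lem_loc}.
\end{proof}

The next lemma says that ellipticity and convexity prevent oscillations of the Hessian.

\begin{lemma}\label{lem_comp}
Let $H^n$ be admissible with $\|H^n\|_*\le1$. Let $F_n\in\fF$, and suppose that $F_n(H^n)\to0$ in $L_{1,\mathrm{loc}}$. Then, along a subsequence, $F_n\to F\in\fF$ pointwise and $H^n\to H$ strongly in $L_{1,\mathrm{loc}}(\bR^d;C(S))$. The limit $H$ is admissible, and $F(H)=0$ a.e.
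\end{lemma}

\begin{proof}
\textbf{1.} Along a subsequence, $H^n$ converges weakly in $L_{q,\mathrm{loc}}(\bR^d;X)$ to an admissible $H$, and $F_n\to F$ pointwise. The latter convergence is uniform on bounded subsets of $X$, since these are precompact in $C(S)$. Hence $F(H^n)\to0$ locally in measure. Being bounded in $L_{q,\mathrm{loc}}$, it tends to zero in $L_{p_0,\mathrm{loc}}$.

Put $\phi_n=-\pi_0*\langle\mu_0,H^n-H\rangle$. By Lemma \ref{lem_pot},
\begin{equation*}
\Da\phi_n=H^n-H-\pi_0*(H^n-H).
\end{equation*}
For each $x$, the last convolution tends to zero weakly in $X$, and hence strongly in $C(S)$. By \eqref{pi0} and dominated convergence, it tends to zero in $L_{q,\mathrm{loc}}(\bR^d;C(S))$. Also $\phi_n\to0$ pointwise. The $\phi_n$ are locally equicontinuous by Lemma \ref{lem_loc}, and $|\phi_n|\le N(1+|x|)^{d/q}$. So we have
\begin{equation*}
T(\phi_n)\to0,\qquad e_n:=|F(H+\Da\phi_n)|\to0\ \text{ in }L_{p_0,\mathrm{loc}} .
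\end{equation*}
Since $F\in\fF$, we have $P[\pm\phi_n]\ge\mp F(H)-e_n$. Lemma \ref{lem_stab} yields $F(H)=0$ a.e.

\textbf{2.} It remains to show that $\Da\phi_n\to0$ in $L_{1,\mathrm{loc}}$. We may assume that $|\Da\phi_n|\to\ell$ weakly in $L_{q,\mathrm{loc}}$, and that $|\Da\phi_n|^q\,dx\to\fm$ vaguely. Let $x_0$ be a Lebesgue point of $H$ and of $\ell$ at which $F(H(x_0))=0$ and $\fm$ has a finite density. Almost every point is of this kind. Take $\mu$ from \eqref{subgrad} with $A=H(x_0)$. Then
\begin{equation*}
L^\mu\phi_n\le F(H(x_0)+\Da\phi_n)\le e_n+\Lambda|H-H(x_0)| .
\end{equation*}
Since $L^\mu\phi_n\to0$ weakly, this one-sided bound implies that
\begin{equation*}
\limsup_{n\to\infty}\fint_{B_r(x_0)}|L^\mu\phi_n|\le2\Lambda\fint_{B_r(x_0)}|H-H(x_0)|,
\end{equation*}
which tends to zero with $r$. The corresponding upper limit of the averages of $|L^\mu\phi_n|^q$ stays bounded as $r\to0$, by the choice of $x_0$. By interpolation,
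\begin{equation*}
\lim_{r\to0}\limsup_{n\to\infty}\fint_{B_r(x_0)}|L^\mu\phi_n|^{p_0}=0 .
\end{equation*}

Now apply Lemma \ref{lem_lin} $(i)$ to $\chi_{x_0,r}\phi_n$. For fixed $r$, the commutator in \eqref{comm} tends to zero in $L_{p_0}$; to see this, let $n\to\infty$ and then $t\to0$. Thus
\begin{equation*}
\Big(\fint_{B_{r/2}(x_0)}\ell\Big)^{p_0}\le\limsup_{n\to\infty}\fint_{B_{r/2}(x_0)}|\Da\phi_n|^{p_0}\le N\limsup_{n\to\infty}\fint_{B_r(x_0)}|L^\mu\phi_n|^{p_0}.
\end{equation*}
Letting $r\to0$, we get $\ell(x_0)=0$. Hence $\ell=0$ a.e.
\end{proof}

\begin{lemma}\label{lem_liou}
If $H$ is admissible, $F\in\fF$, and $F(H)=0$ a.e., then $H$ is constant.
\end{lemma}

\begin{proof}
\textbf{1.} We may assume that $\|H\|_*\le1$. By Lemma \ref{lem_comp}, there are $R_j\to\infty$ such that $H(R_j\,\cdot)\to\bar H$ in $L_{1,\mathrm{loc}}$ and $F(\bar H)=0$. Choose a Lebesgue point $x_0\in B_1$ of $\bar H$ such that $A=\bar H(x_0)$ satisfies $F(A)=0$. Take $\mu$ from \eqref{subgrad}. Then
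\begin{equation*}
h:=\langle\mu,A-H\rangle\ge F(A)-F(H)=0 .
\end{equation*}
Let $V=\pi^\mu*h\ge0$. By Lemma \ref{lem_pot}, $\Da V=H-\pi^\mu*H$. By Jensen's inequality,
\begin{equation*}
P[V]\ge F(H)-F(\pi^\mu*H)\ge0\quad\text{in }\bR^d .
\end{equation*}
We will show that $V=0$.

\textbf{2.} We first prove that $V$ is bounded. For $R\ge1$, put $W_R=W(\cdot/R)$. We may assume that $V\not\equiv0$. Since $V\le N(1+|x|)^{d/q}$, the quotient $V/W_R$ attains its maximum $m>0$ at some point $x_1$. Let $\rho=(R+|x_1|)/2$.

On $B_\rho(x_1)$, the function $mW_R$ is comparable to $V(x_1)$, and $|\Da(mW_R)|\le NV(x_1)\rho^{-\alpha}$ by \eqref{W}. Fix $c$ such that $mW_R\ge2cV(x_1)$ on this ball, and put
\begin{equation*}
v=V-mW_R+cV(x_1)\chi_{x_1,\rho}.
\end{equation*}
Then $\{v>0\}\subset B_\rho(x_1)\cap\{V>cV(x_1)\}$. Since $\|V\|_*<\infty$, this set has measure at most $N\rho^dV(x_1)^{-q}$. On it, $P[v]\ge-NV(x_1)\rho^{-\alpha}$. Lemma \ref{lem_max} with exponent $q$ gives $cV(x_1)=v(x_1)\le N$. Hence $m\le N$, independently of $R$. Letting $R\to\infty$ in $V\le mW_R$, we see that $M:=\sup V<\infty$.

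\textbf{3.} Suppose that $M>0$, and put $V_j=V(R_j\,\cdot)$. Since $V_j(x)=\int h(R_jx-y)\,\pi^\mu(dy)$, dominated convergence shows that $V_j\to\langle\mu,A-\bar H\rangle$ in $L_{1,\mathrm{loc}}$. This limit has Lebesgue value $0$ at $x_0$. Thus, given $\delta>0$, we can fix $r<1$ such that for all large $j$
\begin{equation*}
|\{V_j>M/2\}\cap B_r(x_0)|\le\delta r^d .
\end{equation*}
Apply Lemma \ref{lem_max} to $V_j-M+(M/2)\chi_{x_0,r}$. If $\delta$ is small, we get $V_j\le3M/4$ on $\overline B_{r/2}(x_0)$.

Let $\Phi(x)=e^{-k|x-x_0|^2}-e^{-9k}$. For $z=x-x_0$ and $y\in\bR^d$,
\begin{align*}
\tfrac12\big(\Phi(x+y)+\Phi(x-y)\big)-\Phi(x)&=e^{-k|z|^2}\big(e^{-k|y|^2}\cosh(2kz\cdot y)-1\big)\\
&\ge e^{-k|z|^2}\big(ck^2(z\cdot y)^21_{k|y|^2\le1}-\min\{1,k|y|^2\}\big).
\end{align*}
By H\"older's inequality, $\int_S(z\cdot\omega)^2\mu'(d\omega)\ge c|z|^2$ for all $\mu'\in\fM$. Therefore
\begin{equation*}
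L^{\mu'}\Phi\ge e^{-k|z|^2}k^{\alpha/2}(ck|z|^2-N).
\end{equation*}
We fix $k$ so large that the right side is nonnegative for $|z|\ge r/2$.

The function $v=V_j-M+(M/4)\Phi$ is nonpositive on $\overline B_{r/2}(x_0)$ and outside $B_3(x_0)$, and $P[v]\ge0$ on $\{v>0\}$. By Lemma \ref{lem_max}, $v\le0$. Thus
\begin{equation*}
V\le M-(M/4)(e^{-4k}-e^{-9k})\quad\text{in }B_{R_j}
\end{equation*}
for all large $j$. This contradicts the definition of $M$.

\textbf{4.} We have shown that $V=0$, so $h=0$ a.e. That is, $\langle\mu,H\rangle$ is constant. By \eqref{compat}, $L^\mu(H_\omega*\zeta_\varepsilon)=0$ in $\bR^d$ for every $\omega$. This function grows at most like $|x|^{d/q}$, where $d/q<\min\{1,\alpha\}$. Entire $L^\mu$-harmonic functions with such growth are constant, by \cite[Theorem 2.1]{RS16b}. Hence $H$ is constant.
\end{proof}

\begin{lemma}\label{lem_osc}
For each $\eta>0$ there is $R=R(d,\alpha,\lambda,\Lambda,q,\eta)\ge1$ such that, for all admissible $H$ and all $F\in\fF$,
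\begin{equation*}
\fint_{B_1}|H-(H)_{B_1}|\le\eta\|H\|_*+R\int_{B_R}|F(H)| .
\end{equation*}
\end{lemma}

\begin{proof}
Otherwise the inequality fails with $R=n$ for some $H^n$ and $F_n$. Replacing $F_n$ by $t^{-1}F_n(t\,\cdot)$, we may assume that $\|H^n\|_*=1$. Then $\int_{B_n}|F_n(H^n)|\le N/n$, while the left side exceeds $\eta$. By Lemmas \ref{lem_comp} and \ref{lem_liou}, a subsequence of $H^n$ converges to a constant in $L_1(B_1;C(S))$. This is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm_whole} and \ref{thm_dom}}\label{sec_proof}

\begin{proof}[Proof of Theorem \ref{thm_whole}]
\textbf{1.} Let $q=(p_0+p)/2$. Put $H=\Da u$, $g=\Delta^{\alpha/2}u$, and $f=F(H,\cdot)$. Since the unit ball of $X$ is precompact in $C(S)$, for each $\varepsilon>0$ there is $N_\varepsilon$ such that
\begin{equation*}
|F'(A)-F''(A)|\le\big(\varepsilon+N_\varepsilon\dist(F',F'')\big)|A|_X,\qquad F',F''\in\fF,\ A\in X .
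\end{equation*}
Given $\eta$, take $R$ from Lemma \ref{lem_osc} and set $r_0=R_0/R$. For $x\in\bR^d$ and $r\le r_0$, let $\bar F\in\fF$ be the average of $F(\cdot,y)$ over $y\in B_{Rr}(x)$. By Assumption \ref{assum} and H\"older's inequality,
\begin{equation*}
\fint_{B_{Rr}(x)}|\bar F(H)|\le\bM|f|(x)+\big(\varepsilon+N_\varepsilon\delta_0^{1-1/q}\big)\bM_q|H|_X(x).
\end{equation*}
Now apply Lemma \ref{lem_osc} to $H(x+r\,\cdot)$ and $\bar F$. For
$g^\#_{r_0}(x):=\sup_{r\le r_0}\fint_{B_r(x)}|g-(g)_{B_r(x)}|$, we obtain
\begin{equation}\label{sharp}
g^\#_{r_0}\le N\big(\eta+R^{d+1}(\varepsilon+N_\varepsilon\delta_0^{1-1/q})\big)\bM_q|H|_X+NR^{d+1}\bM|f| .
\end{equation}

If $r_0<\infty$, we also have to consider $r>r_0$. In that case
\begin{equation*}
\fint_{B_r(x)}|g|\le N\fint_{B_{2r}(x)}\fint_{B_{r_0}(y)}|g(z)|\,dz\,dy\le N\bM\big(g^\#_{r_0}+|g*\zeta_{r_0}|\big)(x).
\end{equation*}
Also $\|g*\zeta_{r_0}\|_{L_p}\le Nr_0^{-\alpha}\|u\|_{L_p}$. By Lemma \ref{lem_lin} $(i)$ and the Fefferman--Stein and maximal theorems \cite{St},
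\begin{equation*}
\|H\|_{L_p(\bR^d;X)}\le N\|g\|_{L_p}\le N\|g^\#_{r_0}\|_{L_p}+Nr_0^{-\alpha}\|u\|_{L_p}.
\end{equation*}
We insert \eqref{sharp} and use that $p>q$. Choosing $\eta$, then $\varepsilon$, and then $\delta_0$ small, we absorb the term containing $H$. This proves $(i)$.

\textbf{2.} For $(ii)$ we use hole filling. Put $I(\rho)=\int_{B_\rho}|\Da u|^p$. Let $1\le\rho<\rho'\le2$ and $h=(\rho'-\rho)/2$. Take $\chi\in C_c^\infty(B_{\rho+h})$ with $1_{B_\rho}\le\chi\le1$ and $\|\chi\|_{C^2}\le Nh^{-2}$. Let $\mathcal C=\Da(\chi u)-\chi\Da u$. Then
\begin{equation*}
|F(\Da(\chi u),\cdot)|\le|f|1_{B_\rho}+\Lambda|\Da u|1_{B_{\rho'}\setminus B_\rho}+\Lambda|\mathcal C| .
\end{equation*}
By \eqref{comm}, with $t$ a small multiple of $h^{12/\alpha}$, we have $\|\mathcal C\|_{L_p}^p\le\varepsilon I(\rho')+N_\varepsilon h^{-10p}T(u)^p$ for any $\varepsilon>0$. Applying $(i)$ to $\chi u$, we find that
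\begin{equation*}
I(\rho)\le N_1\big(I(\rho')-I(\rho)\big)+\tfrac12I(\rho')+Nh^{-10p}\big(\|f\|_{L_p(B_2)}+(1+R_0^{-\alpha})T(u)\big)^p .
\end{equation*}
After adding $N_1I(\rho)$ to both sides, the coefficient of $I(\rho')$ is $(N_1+1/2)/(N_1+1)<1$. The iteration lemma \cite[Lemma 6.1]{Gi} gives $(ii)$.
\end{proof}

From now on, $p,\theta,D$, and $F$ are as in Theorem \ref{thm_dom}. For $u\in\cH$, we apply Theorem \ref{thm_whole} $(ii)$ to $u_k$ and the operator $r_k^\alpha F(r_k^{-\alpha}A,x_k+r_kx)$. This operator satisfies Assumption \ref{assum} with $R_0/r_k$ in place of $R_0$. Hence, with $f=F(\Da u,\cdot)$,
\begin{equation}\label{local_k}
\|\Da u_k\|_{L_p(B_1)}\le N\|f_k\|_{L_p(B_2)}+NT(u_k).
\end{equation}
Moreover, $P[\pm u]\ge-|f|$. Summing over $k$ and using Lemmas \ref{lem_norm} and \ref{lem_zero}, we get $\|u\|_\cH\le N\|f\|_\cL$. Writing $\cG u=G(\Da u,\cdot)$, we conclude that
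\begin{equation}\label{apriori}
\|u\|_\cH\le N_0\big(\|\cG u\|_\cL+\|\bar f\|_\cL\big),\qquad u\in\cH .
\end{equation}
The map $\cG:\cH\to\cL$ is Lipschitz by Lemma \ref{lem_norm}. Since $P[\pm(u-v)]\ge\pm(\cG u-\cG v)$, Lemma \ref{lem_zero} also gives
\begin{equation}\label{diff}
\cT(u-v)\le N\|\cG u-\cG v\|_\cL .
\end{equation}
In particular, $\cG$ is injective.

We call the data \emph{regular} if $\bar f$ vanishes outside a compact subset of $D$ and, for some $K$,
\begin{equation*}
|G(A,x)-G(A,y)|\le K|x-y|(1+|A|).
\end{equation*}
The following lemma replaces the linearization in the method of continuity.

\begin{lemma}\label{lem_defect}
Let the data be regular, $u_n\to u$ weakly in $\cH$, and $f\in\cL$. Then
\begin{equation*}
\limsup_{n\to\infty}\|u_n-u\|_\cH\le N_2\limsup_{n\to\infty}\|\cG u_n-f\|_\cL,
\end{equation*}
where $N_2=N_2(d,\alpha,\lambda,\Lambda,p,\theta,R_0,D)$.
\end{lemma}

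\begin{proof}
Denote the upper limit on the right by $e$, and put $\phi_n=u_n-u$. Then $\phi_n\to0$ uniformly, and
\begin{equation*}
P[\pm\phi_n]\ge\pm(f-\cG u)-|\cG u_n-f| .
\end{equation*}
Lemma \ref{lem_stab} gives $\|\cG u-f\|_\cL\le Ne$. Hence $\limsup\|\cG u_n-\cG u\|_\cL\le Ne$. By \eqref{diff}, $\limsup\cT(\phi_n)\le Ne$. In view of Lemma \ref{lem_norm}, it remains to prove that $\limsup\|\Da\phi_n\|_\cL\le Ne$.

Given $\varepsilon>0$, choose $A\in C_c(D;C(S))$ with $\|\Da u-A\|_\cL\le\varepsilon$. Then
\begin{equation*}
|G(A+\Da\phi_n,\cdot)-G(A,\cdot)|\le e_n:=|\cG u_n-\cG u|+2\Lambda|\Da u-A|,
\end{equation*}
and $\limsup\|e_n\|_\cL\le N(e+\varepsilon)$.

For all but finitely many $k$, both $A$ and $\bar f$ vanish on $B_{2r_k}(x_k)$. On these balls $|F(\Da\phi_n,\cdot)|\le e_n$. By \eqref{local_k}, the corresponding balls $B_{r_k}(x_k)$ together contribute at most $N\|e_n\|_\cL+N\cT(\phi_n)$ to $\|\Da\phi_n\|_\cL$.

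The other balls $B_{r_k}(x_k)$ lie in a compact subset of $D$. Cover it by finitely many balls $B_\rho(y_i)$ whose doubles have bounded overlap. The functions
\begin{equation*}
F_i(B)=G(A(y_i)+B,y_i)-G(A(y_i),y_i)
\end{equation*}
belong to $\fF$ and do not depend on $x$. On $B_{2\rho}(y_i)$ we have
\begin{equation*}
|F_i(\Da\phi_n)|\le e_n+\sigma(\rho)(1+|\Da\phi_n|),
\end{equation*}
where $\sigma(\rho)\to0$ as $\rho\to0$, uniformly in $i$ and $n$. By Theorem \ref{thm_whole} $(ii)$ and scaling,
\begin{equation*}
\|\Da\phi_n\|_{L_p(B_\rho(y_i))}\le N\|F_i(\Da\phi_n)\|_{L_p(B_{2\rho}(y_i))}+N\rho^{d/p-\alpha}\sup|\phi_n| .
\end{equation*}
We raise this to the power $p$, multiply by $d_{y_i}^{\theta-d+\alpha p/2}$, and sum over $i$. Recall that $\Da\phi_n$ is bounded in $\cL$. Letting $n\to\infty$, then $\rho\to0$, and then $\varepsilon\to0$, we obtain the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dom}]
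The estimate and the uniqueness follow from \eqref{apriori}, \eqref{diff}, and Lemma \ref{lem_norm}. We prove existence.

\textbf{1.} We first show that $\Delta^{\alpha/2}:\cH\to\cL$ is onto. By \eqref{apriori} for this operator, its range is closed, so it suffices to treat $f\in C_c^\infty(D)$. Since $D$ satisfies the exterior cone condition, classical potential theory gives $u\in C(\bR^d)\cap C^\infty(D)$ with $\Delta^{\alpha/2}u=f$ in $D$ and $u=0$ outside $D$. By comparison, $|u|\le Nb_{\gamma_2}$. Hence $T(u_k)\le Nr_k^{\gamma_2}$, and $\cT(u)<\infty$ by \eqref{gammas}. Lemma \ref{lem_norm} shows that $u\in\cH$.

\textbf{2.} Assume that the data are regular. Put $\cE=\cG-\Delta^{\alpha/2}$ and $\cG_t=\Delta^{\alpha/2}+t\cE$ for $t\in[0,1]$. The estimates \eqref{apriori} and \eqref{diff} and Lemma \ref{lem_defect} hold for $\cG_t$, uniformly in $t$. The map $\cE:\cH\to\cL$ is Lipschitz, say with constant $N_3$.

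Suppose that $\cG_t$ is onto. Its inverse $\mathcal S$ is continuous. Indeed, if $f_n\to f$ in $\cL$, then $\mathcal Sf_n$ is bounded. By Lemma \ref{lem_defect}, each weakly convergent subsequence converges strongly, and its limit must be $\mathcal Sf$.

Let $f\in\cL$, and let $s\in[0,1]$ satisfy $|s-t|N_3\max\{N_0,N_2\}\le1/2$. The space $\cL$ is an $L_p$ space over a finite measure. Conditional expectations on finite partitions of $D$ thus give finite rank operators $J_n$ on $\cL$ such that $\|J_n\|\le1$ and $J_n\to1$ strongly. By \eqref{apriori}, the maps
\begin{equation*}
h\mapsto f-(s-t)J_n\cE(\mathcal Sh)
\end{equation*}
send one large closed ball of $\cL$ into itself. They are continuous and have finite-dimensional ranges, so they have fixed points $h_n$ in this ball. Along a subsequence, $u_n=\mathcal Sh_n\to u$ weakly in $\cH$. We have
\begin{equation*}
\cG_tu_n-\big(f-(s-t)\cE u\big)=(t-s)\big(J_n(\cE u_n-\cE u)+(J_n-1)\cE u\big).
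\end{equation*}
Lemma \ref{lem_defect} now gives
\begin{equation*}
\limsup\|u_n-u\|_\cH\le\tfrac12\limsup\|u_n-u\|_\cH .
\end{equation*}
Thus $u_n\to u$ strongly, and $\cG_su=f$. So $\cG_s$ is onto. Starting from Step 1, we reach $\cG_1=\cG$ in finitely many steps.

\textbf{3.} In the general case, let $E_n=\{x\in D:d_x>1/n,\ \bar f(x)\le n\}$. Let $G_n'=G$ for $x\in E_n$, and $G_n'=F$ for all other $x\in\bR^d$. Mollifying in $x$, define
\begin{equation*}
G_n=G_n'*\zeta_{\varepsilon_n},\qquad F_n=F*\zeta_{\varepsilon_n},\qquad\bar f_n=(\bar f1_{E_n})*\zeta_{\varepsilon_n}.
\end{equation*}
Each $F_n$ satisfies Assumption \ref{assum} with the same $\delta_0$ and $R_0$. If $\varepsilon_n\to0$ fast enough, then these data are regular, $\bar f_n\to\bar f$ in $\cL$, and $G_n(A,\cdot)\to G(A,\cdot)$ in measure on $D$ for all $A$ in a countable dense subset of $C(S)$. The $G_n$ are uniformly Lipschitz in $A$, and $|G_n(A,\cdot)|\le\Lambda|A|+\bar f_n$. It follows that $G_n(\Da v,\cdot)\to\cG v$ in $\cL$ for each $v\in\cH$.

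By Step 2, there are $u_n\in\cH$ with $G_n(\Da u_n,\cdot)=0$. By \eqref{apriori}, a subsequence converges weakly to some $u\in\cH$. Then
\begin{equation*}
P[\pm(u_n-u)]\ge\mp\,\cG u-|G_n(\Da u,\cdot)-\cG u| ,
\end{equation*}
and Lemma \ref{lem_stab} yields $\cG u=0$.
\end{proof}

\appendix

\section{Linear operators with constant coefficients}\label{app}

\begin{proof}[Proof of Lemma \ref{lem_lin}]
By approximation, we may assume that $u$ is a Schwartz function in $(i)$ and is smooth in $(ii)$.

\textbf{1.} Take $\varphi\in C_c^\infty(\{1/2<|\xi|<2\})$ with $\sum_j\varphi(2^{-j}\xi)=1$ for $\xi\ne0$. Let $-a(\xi)$ be the symbol of $L^\mu$. For $\varepsilon\ge0$, define $g^\varepsilon$ and $k^\varepsilon_\omega$ by
\begin{equation*}
\widehat{g^\varepsilon}(\xi)=\frac{\varphi(\xi)}{\varepsilon|\xi|^2+a(\xi)},\qquad k^\varepsilon_\omega=-L_\omega g^\varepsilon .
\end{equation*}
Put $\|k\|_\circ=\int(1+|x|)^{2\kappa}(|k|+|\nabla k|)\,dx$. We claim that, uniformly in $\varepsilon$ and $\mu$,
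\begin{equation}\label{kernel}
\|k^\varepsilon_\omega\|_\circ\le N,\qquad\|k^\varepsilon_\omega-k^\varepsilon_{\omega'}\|_\circ\le N|\omega-\omega'|^{2\kappa}.
\end{equation}

Split $a=a'+a''$ according to jumps of length at most $1$ and greater than $1$. On the support of $\varphi$, we have $a'\ge c$, and all derivatives of $a'$ are bounded. Hence each Schwartz seminorm of the inverse Fourier transform $g_t$ of $\varphi e^{-t(\varepsilon|\xi|^2+a')}$ is at most $Ne^{-ct}$. The function $e^{-ta''}$ is the Fourier transform of a compound Poisson law $\nu_t$. Since $2\kappa<\min\{1,\alpha\}$, subadditivity gives $\int(1+|x|)^{2\kappa}d\nu_t\le1+Nt$. From $g^\varepsilon=\int_0^\infty g_t*\nu_t\,dt$, we get $\|D^mg^\varepsilon\|_\circ\le N_m$ for all $m$.

Let $\delta_yg=g(\cdot+y)+g(\cdot-y)-2g$. The last bound implies that
\begin{equation*}
\|\delta_{r\omega}g^\varepsilon\|_\circ\le N\min\{r^2,r^{2\kappa}\},\qquad
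\|\delta_{r\omega}g^\varepsilon-\delta_{r\omega'}g^\varepsilon\|_\circ\le N\min\{r^2,r^{4\kappa}\}|\omega-\omega'|^{2\kappa}.
\end{equation*}
Since $4\kappa<\alpha$, integration against $r^{-1-\alpha}dr$ proves \eqref{kernel}.

\textbf{2.} With $h=\varepsilon\Delta u+L^\mu u$ and $\varepsilon_j=2^{j(2-\alpha)}\varepsilon$, we have
\begin{equation*}
L_\omega u=\sum_{j\in\mathbb Z}2^{jd}k^{\varepsilon_j}_\omega(2^j\cdot)*h .
\end{equation*}
By \eqref{kernel}, the definition of $X$, and Minkowski's inequality (recall that $p\ge q_1$), it suffices to prove the scalar versions of $(i)$ and $(ii)$ for sums
\begin{equation*}
\sum_jk_j*h,\qquad k_j=2^{jd}k^j(2^j\cdot).
\end{equation*}
Here $\|k^j\|_\circ\le1$, and $\widehat{k^j}$ is supported in the support of $\varphi$.

Every partial sum has a uniformly bounded multiplier. It also satisfies H\"ormander's condition, because
\begin{equation*}
\int_{|x|>2|y|}|k_j(x-y)-k_j(x)|\,dx\le N\min\{2^j|y|,(2^j|y|)^{-2\kappa}\}.
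\end{equation*}
So the partial sums are uniformly bounded on $L_p$ \cite{St}. This gives $(i)$.

\textbf{3.} For $(ii)$, we may assume by scaling that $Q$ is the unit cube centered at $0$. Since $\int k_j=0$, we may subtract the given constant from $h$. Normalize $h$ so that the supremum on the right side of $(ii)$ equals $1$. As $d/p\le\kappa$, we then have $\|h(\cdot-y)\|_{L_p(Q)}\le N(1+|y|)^{2\kappa}$. By Minkowski's inequality,
\begin{align*}
\|\nabla k_j*h\|_{L_p(Q)}&\le N2^{(1-2\kappa)j},&&j<0,\\
\|k_j*(h1_{(3Q)^c})\|_{L_p(Q)}&\le N\int_{|y|\ge1}|k_j(y)||y|^{2\kappa}dy\le N2^{-2\kappa j},&&j\ge0 .
\end{align*}
Finally, $\sum_{j\ge0}k_j*(h1_{3Q})$ is bounded in $L_p$ by Step 2. Summing these estimates, and using Poincar\'e's inequality for $j<0$, we obtain $(ii)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCL} K. Ball, E. A. Carlen, and E. H. Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, Invent. Math. 115 (1994).

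\bibitem{BC} R. F. Bass and Z.-Q. Chen, Systems of equations driven by stable processes, Probab. Theory Related Fields 134 (2006).

\bibitem{Ca} L. A. Caffarelli, Interior a priori estimates for solutions of fully non-linear equations, Ann. of Math. 130 (1989).

\bibitem{CCKS} L. Caffarelli, M. G. Crandall, M. Kocan, and A. \'Swi\c{e}ch, On viscosity solutions of fully nonlinear equations with measurable ingredients, Comm. Pure Appl. Math. 49 (1996).

\bibitem{CS09} L. Caffarelli and L. Silvestre, Regularity theory for fully nonlinear integro-differential equations, Comm. Pure Appl. Math. 62 (2009).

\bibitem{CS11} L. Caffarelli and L. Silvestre, The Evans--Krylov theorem for nonlocal fully nonlinear equations, Ann. of Math. 174 (2011).

\bibitem{CKR} J.-H. Choi, K.-H. Kim, and J. Ryu, Sobolev regularity theory for the non-local elliptic and parabolic equations on $C^{1,1}$ open sets, Discrete Contin. Dyn. Syst. 43 (2023).

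\bibitem{CR} R. R. Coifman and R. Rochberg, Another characterization of BMO, Proc. Amer. Math. Soc. 79 (1980).

\bibitem{DJK} H. Dong, P. Jung, and D. Kim, Boundedness and $L_p$-estimates for non-local operators with square-Dini continuous coefficients, arXiv:2611.31039.

\bibitem{DK} H. Dong and N. V. Krylov, Fully nonlinear elliptic and parabolic equations in weighted and mixed-norm Sobolev spaces, Calc. Var. Partial Differential Equations 58 (2019).

\bibitem{DKL} H. Dong, N. V. Krylov, and X. Li, On fully nonlinear elliptic and parabolic equations with VMO coefficients in domains, St. Petersburg Math. J. 24 (2013).

\bibitem{DR} H. Dong and J. Ryu, Nonlocal elliptic and parabolic equations with general stable operators in weighted Sobolev spaces, SIAM J. Math. Anal. 56 (2024).

\bibitem{DR2} H. Dong and J. Ryu, $L_p$-estimates for nonlocal equations with general L\'evy measures, arXiv:2512.24704.

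\bibitem{Gi} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{GR} F. Grube and X. Ros-Oton, Boundary regularity for general elliptic operators of order $2s$, arXiv:2605.18711.

\bibitem{GS} N. Guillen and R. W. Schwab, Aleksandrov--Bakelman--Pucci type estimates for integro-differential equations, Arch. Ration. Mech. Anal. 206 (2012).

\bibitem{JX} Y. Jiang and L. Xu, A counterexample to integral Aleksandrov--Bakelman--Pucci estimates for a nonlocal operator, arXiv:2610.16162.

\bibitem{KK} K.-H. Kim and N. V. Krylov, On the Sobolev space theory of parabolic and elliptic equations in $C^1$ domains, SIAM J. Math. Anal. 36 (2004).

\bibitem{Ki} S. Kitano, $W^{\sigma,p}$ a priori estimates for fully nonlinear integro-differential equations, preprint, 2022.

\bibitem{K99} N. V. Krylov, Weighted Sobolev spaces and Laplace's equation and the heat equations in a half space, Comm. Partial Differential Equations 24 (1999).

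\bibitem{K10} N. V. Krylov, On Bellman's equations with VMO coefficients, Methods Appl. Anal. 17 (2010).

\bibitem{Lo} S. V. Lototsky, Sobolev spaces with weights in domains and boundary value problems for degenerate elliptic equations, Methods Appl. Anal. 7 (2000).

\bibitem{RS16a} X. Ros-Oton and J. Serra, Boundary regularity for fully nonlinear integro-differential equations, Duke Math. J. 165 (2016).

\bibitem{RS16b} X. Ros-Oton and J. Serra, Regularity theory for general stable operators, J. Differential Equations 260 (2016).

\bibitem{R} J. Ryu, Sobolev regularity for nondivergence form nonlocal equations with irregular kernels, arXiv:2611.20875.

\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007).

\bibitem{SS} R. W. Schwab and L. Silvestre, Regularity for parabolic integro-differential equations with very irregular kernels, Anal. PDE 9 (2016).

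\bibitem{Se} J. Serra, $C^{\sigma+\alpha}$ regularity for concave nonlocal fully nonlinear elliptic equations with rough kernels, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem{St} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem{Tr} H. Triebel, \emph{Theory of function spaces II}, Birkh\"auser, 1992.

\bibitem{U} A. Uchiyama, A constructive proof of the Fefferman--Stein decomposition of $\mathrm{BMO}(\bR^n)$, Acta Math. 148 (1982).

\bibitem{Yu} H. Yu, $W^{\sigma,\epsilon}$-estimates for nonlocal elliptic equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

\end{thebibliography}

\end{document}
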